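# The extended rank likelihood is efficient for all margins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth semiparametric copula and transformation models whose margins are unknown and arbitrary: continuous, discrete or mixed. We prove that the extended rank likelihood is locally asymptotically normal with the efficient score and information. Its maximizer and its posterior mean are semiparametrically efficient, and its posterior satisfies a Bernstein–von Mises theorem. This answers two questions of Hoff, Niu and Wellner (2014). It also proves a conjecture of Hoff and Basu (2026) for a class of covariate distributions that includes the bounded and the log-concave ones.

## 1. The problem and previous results

We observe i.i.d. pairs $(Y_i,X_i)$, $i\le n$, with
$$Y_{ij}=G_j(U_{ij}),\qquad j=1,\dots,d .$$
The functions $G_j:(0,1)\to\mathbb R$ are unknown and nondecreasing. Given the covariate $X_i=x$, the latent vector $U_i\in(0,1)^d$ has a positive density $c_\theta(u|x)$, where $\theta$ lies in an open set $\Theta\subset\mathbb R^k$. The law of $X_i$ does not depend on $\theta$.

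We normalize so that each $U_{ij}$ is unconditionally uniform for every $\theta$. Without covariates this is the semiparametric copula model. Regression models $Y=G(Z)$ take this form after a probability integral transform of $Z$.

The *extended rank likelihood* of Pettitt and Hoff [6] is
$$L_n(\theta)=\int_{D(Y)}\prod_{i=1}^n c_\theta(u_i|X_i)\,du,\qquad D(Y)=\{u:\ Y_{ij}<Y_{i'j}\Rightarrow u_{ij}<u_{i'j}\}.$$
It uses $Y$ only through its ranks and ties, and it is unaffected by the normalization. When ties occur, it is not the likelihood of the observed ranks, because the pattern of ties depends on the latent data.

We address three questions.

1. Can estimators based solely on ranks be efficient in general semiparametric copula models? (Hoff, Niu and Wellner [8, §1].)
2. Is the maximum rank likelihood estimator efficient? This is posed in [8, §1] for Gaussian copulas with continuous margins.
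3. In the model $Y=G(\beta^\top X+\zeta)$ with $\zeta\sim N(0,1)$, do estimators based on $L_n$ "achieve asymptotic efficiency across the full range of ordinal data types"? Hoff and Basu [7, §3] expect that they do.

**Known results without ties.**

- Klaassen and Wellner [10] found an efficient rank estimator for the bivariate Gaussian copula.
- For general Gaussian copulas, Hoff, Niu and Wellner [8] found the limit law of the local rank likelihood ratio. Segers, van den Akker and Werker [15] constructed an efficient one-step rank estimator.
- For other copulas, pseudo-likelihood is generally inefficient [5]. The sieve estimator of Chen, Fan and Tsyrennikov [3] is efficient but not rank-based.
- Bickel and Ritov [2] showed that ranks lose no information in univariate transformation models. Efficient nonparametric likelihood estimators are also known in survival models with bounded follow-up [17].

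**Known results with ties.**

- Murray et al. [12] give posterior consistency for Gaussian copulas. Feldman and Gu [4] obtain posterior concentration in another copula family under a high-level contrast assumption.
- Nasri and Rémillard [13] study pseudo-likelihood estimators with arbitrary margins.
- Hoff and Basu [7, Theorem 3] prove efficiency of the posterior mean for a single binary response. To my knowledge this is the only previous efficiency theorem for $L_n$ with ties.

**What is new.** Under the regularity conditions below, the answer to all three questions is yes. There is no restriction on the atoms of the margins, which may be infinite in number or even dense. The efficient score need not have a closed form.

**The idea.** Neumeyer and Omelka [14] exploit the fact that the derivative of the copula mapping annihilates perturbations $\sum_jH_j(u_j)\,\partial_jC(u)$, which arise from distorting the margins. Such perturbations need not converge. It suffices to bound a second-order remainder uniformly over all small distortions.

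We apply this principle to the efficient score (Lemma 4). It lets us replace the latent order statistics by those of an independent "ghost" sample. In the ghost experiment, $L_n$ is an exact likelihood. An entropy bound then carries the conclusions back to the real data.

## 2. Results

Let $P_\theta$ be the law of $(U,X)$. Put $\ell_\theta=\log c_\theta$ and $\dot\ell_\theta=\nabla_\theta\ell_\theta$. We drop the subscript at the true value $\theta_0$. Write
$$\omega(t)=t(1-t),\qquad v_j=\log\frac{u_j}{1-u_j},\qquad D_j=\frac{\partial}{\partial v_j}=\omega(u_j)\frac{\partial}{\partial u_j}.$$

**(A1)** The function $\ell_\theta$ is $C^2$ in $(\theta,v)$. There is $w\ge0$ with $Ee^{w(X)}<\infty$ such that, for $\theta$ in any compact set, $\ell_\theta$ and its derivatives of order at most two are bounded by $M=C(1+|v|+w(x))^C$.

**(A2)** $E[\,|D_j\ell|^4\mid U_j]\le C$ for each $j$, at $\theta_0$.

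**(A3)** There are $\epsilon_0>0$ and a finite vector $\varphi$ of functions of the form $\alpha(x)1\{G(u)\le y\}$, with $\alpha$ bounded and $y\in(-\infty,\infty]^d$, such that
$$|P_\theta\varphi-P\varphi|\ge\epsilon_0\min(1,|\theta-\theta_0|)\qquad(\theta\in\Theta).$$

Condition (A3) expresses identifiability. Suppose that, with the margins held fixed, $\theta_0$ is identifiable and has nonsingular Fisher information. Then compactness gives (A3) on every compact subset of $\Theta$.

### The efficient score

Let $\mathbb H$ be the space of $h=(h_1,\dots,h_d)$ with $h_j\in L^2(0,1)$ and $\int h_j=0$. Put $H_j(t)=\int_0^th_j$ and
$$A_\theta h=\frac1{c_\theta}\sum_j\frac{\partial}{\partial u_j}(H_jc_\theta)=\sum_j\Big(h_j(u_j)+\frac{H_j(u_j)}{\omega(u_j)}D_j\ell_\theta\Big).$$
In a copula model, $c_\theta A_\theta h$ is exactly the density of the perturbation considered in [14].

Hardy's inequality gives $\|H_j/\omega\|_q\le C_q\|h_j\|_q$ for $1<q\le\infty$. By (A2), $A$ is therefore bounded from $L^q$ to $L^q(P)$ for $4/3\le q\le4$. By (A1), each $A_\theta:\mathbb H\to L^1(P_\theta)$ is bounded.

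Write $\Pi_{\mathcal B}$ for conditional expectation under $P$ given a $\sigma$-field $\mathcal B$, and let $\mathcal Y=\sigma(Y,X)$. For bounded $h$, the path $r\mapsto (G_j\circ(\mathrm{id}+rH_j)^{-1})_j$ has score $\Pi_{\mathcal Y}Ah$. These paths realize all bounded scores for the margins of $Y$.

Let $\mathcal N$ be the closure of $\Pi_{\mathcal Y}A\mathbb H$ in $L^2(P)$. The *efficient score* $\tilde\ell$ is the projection of $\Pi_{\mathcal Y}\dot\ell$ onto $\mathcal N^\perp$. Put
$$I=P\tilde\ell\tilde\ell^\top,\qquad\Delta_n=n^{-1/2}\sum_i\tilde\ell(Y_i,X_i).$$
The matrix $I^{-1}$ is the variance bound for regular estimators that use the **full data**. An estimator is efficient if
$$\sqrt n(\hat\theta_n-\theta_0)=I^{-1}\Delta_n+o_P(1).\tag{1}$$
See [1, §4.7] and [16, Ch. 25].

**Theorem 1.** Assume (A1)–(A3), and let $G_1,\dots,G_d$ be nondecreasing. Then $I$ is positive definite, and the following hold.

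**(a)** There is $\epsilon>0$ such that, for every $K$, with probability tending to one,
$$\sup_{|a|\le(\log n)^K}\Big|\log\frac{L_n(\theta_0+a/\sqrt n)}{L_n(\theta_0)}-a^\top\Delta_n+\tfrac12a^\top Ia\Big|\le n^{-\epsilon}.$$
This part needs only (A1) and (A2), and it is uniform in $G$.

**(b)** Any maximizer of $L_n$ over a compact set $\Theta_0\subset\Theta$ with $\theta_0$ in its interior satisfies (1).

**(c)** Let the prior $\pi$ have a density that is continuous and positive at $\theta_0$, and let the posterior be proportional to $L_n\,d\pi$. The total variation distance between the posterior law of $\sqrt n(\theta-\theta_0)$ and $N(I^{-1}\Delta_n,I^{-1})$ tends to zero in probability. If $\pi$ has a finite mean, the posterior mean satisfies (1).

**Theorem 2.** Suppose no $G_j$ is constant. Then (A1)–(A3) hold at every parameter value in the following models.

**(i)** Clayton copulas ($\theta>0$, $d\ge2$), bivariate Gumbel copulas ($\theta>1$), and Student copulas with fixed degrees of freedom and nonsingular correlation matrix.

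**(ii)** The Gaussian models $Y_j=G_j(\beta_j^\top X+\zeta_j)$, $j\le d$, with parameter $(\beta,\Sigma)$. Here $\zeta\sim N_d(0,\Sigma)$ is independent of $X$, and $\Sigma$ is a nonsingular correlation matrix. The covariate is either absent, or has nonsingular covariance and equals $X'+X''$, with $X'$ bounded and $X''$ log-concave and independent of $X'$. Either summand may vanish.

In case (ii), with probability tending to one, $L_n$ attains its maximum over the **whole** parameter space, and every maximizer satisfies (1). The same holds for $C^2$ submodels with $|(\beta,\Sigma)(\theta)-(\beta,\Sigma)(\theta_0)|\ge\epsilon\min(1,|\theta-\theta_0|)$.

Theorem 1 answers Question 1. Theorem 2(ii) without covariates answers Question 2, and with $d=1$ it answers Question 3 for the stated covariates. Heavy-tailed covariates are not covered. For a binary response, [7] needs only six moments of $X$.

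### Conventions and standard tools

Positive constants $C$ and $\epsilon$ may change from line to line, and $n$ is large. Put $\lambda=(\log n)^K$ and $p=(\log n)^{K'}$, where $K'\ge K\ge2$ are fixed below.

The notation $a\lesssim b$ means $a\le(\log n)^Cb$, where $C$ may depend on $K$ and $K'$. Exponents in $n^{-\epsilon}$ never depend on $K$ or $K'$. No constant in the proof of Theorem 1(a) depends on $G$.

Call $\theta$ *local* if $|\theta-\theta_0|\le\lambda/\sqrt n$.

Uniform margins and (A1) give $\|M\|_{L^r(P_\theta)}\le(Cr)^C$ for $r\ge1$. Taylor's formula for $c_\theta$ and Fubini's theorem then give $P_\theta\dot\ell_\theta=0$ and, for $\theta$ near $\theta_0$,
$$\begin{aligned}|P_\theta\xi-P\xi|&\le C|\theta-\theta_0|&&\text{if }|\xi|\le M^2,\\ |P_\theta\xi-P\xi-P[\xi\dot\ell^\top](\theta-\theta_0)|&\le C|\theta-\theta_0|^2&&\text{if }|\xi|\le1.\end{aligned}\tag{2}$$

The function $L_n$ is positive, and it is continuous by Scheffé's lemma. By Fubini's theorem, it almost surely has a weak gradient given by differentiating under the integral.

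We use two standard inequalities. For centered i.i.d. $\xi_i$ and $r\ge2$, Rosenthal's inequality gives
$$\Big\|\sum_{i\le n}\xi_i\Big\|_r\le Cr\big(\sqrt n\|\xi_1\|_2+n^{1/r}\|\xi_1\|_r\big).\tag{3}$$
For a continuous, weakly differentiable $F$ on a ball $B\subset\mathbb R^k$ of radius $b$, and $r\ge k+1$, Morrey's inequality gives
$$\sup_BF-\inf_BF\le C_k\,b\,\big(\operatorname{avg}_B|\nabla F|^r\big)^{1/r}.\tag{4}$$

## 3. The ghost experiment

Under $\mathbb P_\theta$, let $(U_i,X_i)_{i\le n}$ be i.i.d. with law $P_\theta$. Let $V$ be an independent $n\times d$ array of i.i.d. uniform variables.

Let $R_{ij}$ be the rank of $U_{ij}$ in its column, and let $V_{(r),j}$ be the $r$-th smallest entry in column $j$ of $V$. Define
$$U^*_{ij}=V_{(R_{ij}),j},\qquad Y^*_{ij}=G_j(U^*_{ij}),\qquad\mathcal O=\sigma(X_1,\dots,X_n,V,Y^*).$$
Let $L_n^*$ be the extended rank likelihood computed from $(Y^*,X)$. Write $\|\cdot\|_{p,\theta}$ for the $L^p(\mathbb P_\theta)$ norm.

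**Lemma 1.**

(i) On $\mathcal O$, $d\mathbb P_\theta/d\mathbb P_{\theta_0}=L_n^*(\theta)/L_n^*(\theta_0)$. Moreover,
$$S(\theta):=\nabla\log L^*_n(\theta)=\mathbb E_\theta\Big[\sum_i\dot\ell_\theta(U_i,X_i)\Bigm|\mathcal O\Big].$$

(ii) Let $Q$ be the law of $(U^*_i,X_i)_{i\le n}$ under $\mathbb P_{\theta_0}$. Then $\mathrm{KL}(P^n\|Q)\le(\log n)^{K_0}$, where $K_0$ depends only on the model.

*Proof.* (i) Given $V$, the multiset of values in each column of $Y^*$ is fixed. For any columnwise arrangement $y$ of these values, $\{Y^*=y\}=\{U\in D(y)\}$ almost surely. Since $V$ is independent of $(U,X)$,
$$\mathbb P_\theta(Y^*=y\mid X,V)=\int_{D(y)}\prod_ic_\theta(u_i|X_i)\,du .$$
Both claims follow.

(ii) The column order statistics of $V$ have constant density $(n!)^d$. Hence the conditional density of $U^*$ given $X$, at an array with rank matrix $r$, is
$$(n!)^d\,\mathbb P_{\theta_0}(R=r\mid X)=E_V\exp\sum_i\ell\big((V_{(r_{ij}),j})_j,X_i\big).$$
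This is Hoeffding's formula for rank probabilities. Jensen's inequality gives
$$\mathrm{KL}(P^n\|Q)\le n\,\mathbb E_{\theta_0}[\ell(U_1,X_1)-\ell(U_1^*,X_1)].\tag{5}$$

Condition on $(U_1,X_1)=(u,x)$. Put $W_j=U^*_{1j}-u_j$ and $\omega_j=\omega(u_j)$. Then $R_{1j}-1\sim\mathrm{Bin}(n-1,u_j)$, and given $R_{1j}=r$ we have $U^*_{1j}\sim\mathrm{Beta}(r,n+1-r)$. If $\omega_j\ge(\log n)^2/n$, it follows that
$$|EW_j|\le1/n,\qquad EW_j^2\le C\omega_j/n,\qquad\Pr(|W_j|>\omega_j/2)\le n^{-2}.\tag{6}$$
For the last bound, note that $U^*_{1j}>s$ exactly when $\#\{i:V_{ij}\le s\}\le R_{1j}-1$. Apply Bernstein's inequality to the difference of these independent binomial variables, with $s=u_j\pm\omega_j/2$.

Consider the event that $w(X_1)>\log n$, or some $\omega_j<(\log n)^2/n$, or some $|W_j|>\omega_j/2$. Its probability is at most $C(\log n)^2/n$. Both $U_1$ and $U_1^*$ have uniform margins. By Hölder's inequality with exponent $\log n$, this event contributes at most $(\log n)^C/n$ to the expectation in (5).

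Off this event, (A1) and Taylor's formula give
$$\Big|\ell(U_1^*,x)-\ell(u,x)-\sum_j\frac{W_j}{\omega_j}D_j\ell(u,x)\Big|\le(\log n)^C\sum_j\frac{W_j^2}{\omega_j^2}.$$
By (6), the remaining conditional contribution is at most $(\log n)^C\sum_j(n\omega_j)^{-1}$. Finally, $\int_{\omega\ge1/n}dt/\omega(t)\le C\log n$. ∎

From now on take $K>K_0$, which loses nothing in Theorem 1(a). The entropy inequality
$$P^n(B)\le\frac{\mathrm{KL}(P^n\|Q)+\log2}{\log(1/Q(B))}$$
gives the **transfer rule**
$$Q(B_n)\le Ce^{-\lambda}\quad\Longrightarrow\quad P^n(B_n)\to0.\tag{7}$$

## 4. Approximating the efficient score on a finite table

Call $t\in(0,1)$ a *cut point* of $G_j$ if $G_j$ is not constant on any neighborhood of $t$. Then $1\{U_j\le t\}$ is almost surely a function of $Y_j$.

A *table* consists of finitely many cut points, called thresholds, in each coordinate. Its $\sigma$-field $\mathcal T$ is generated by $X$ and the cell containing $U$. Up to null sets, $\mathcal T\subset\mathcal Y$.

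**Lemma 2.** Let $h\in\mathbb H$.

(i) $P[\chi(U_j)Ah]=\int\chi h_j$ for all $\chi\in L^2(0,1)$.

(ii) If each $H_j$ vanishes at the thresholds in coordinate $j$, then $\Pi_{\mathcal T}Ah=0$.

(iii) $\mathbb E_\theta[\sum_i(A_\theta h)(U_i,X_i)\mid\mathcal O]=0$.

*Proof.* By continuity we may take $\chi$ smooth and each $H_j$ smooth with compact support. In (ii) we may take that support to avoid the thresholds. Then (i) and (ii) follow by integration by parts, one coordinate at a time.

For (iii), it suffices to treat one coordinate $j$. Fix the covariates and the other columns. The sum, multiplied by the joint density, is the divergence in column $j$ of the vector field
$$(H_j(u_{ij}))_{i\le n}\prod_ic_\theta(u_i|X_i).$$
Integrate over a simplex on which that column has a fixed ordering and lies in $[b,1-b]$, with $b$ small. The field is tangent to each face $u_{ij}=u_{i'j}$. Its normal component also vanishes on the outer faces, because $H_j(b)=H_j(1-b)=0$. So the integral is zero.

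Letting $b\downarrow0$ shows that the conditional expectation given $(X,R,V)$ vanishes. These variables determine $\mathcal O$. ∎

For Gaussian copulas, (i) appears in [15, Lemma 2.4].

**Proof that $I$ is positive definite.** Suppose $b^\top\tilde\ell=0$ with $b\ne0$. Then $\Pi_{\mathcal Y}Ah^{(r)}\to\Pi_{\mathcal Y}b^\top\dot\ell$ in $L^2$ for some sequence $h^{(r)}$. For each cut point $t$, Lemma 2(i) gives
$$H_j^{(r)}(t)\to P[1\{U_j\le t\}\,b^\top\dot\ell]=0,$$
since the margins do not depend on $\theta$.

The vector $\varphi$ in (A3) is measurable with respect to a fixed table. By Lemma 2(ii), $P[\varphi Ah]$ is a linear function of the values of the $H_j$ at its thresholds. Hence $P[\varphi\,b^\top\dot\ell]=0$. By (2), this contradicts (A3). ∎

### Choice of table

Put $\eta=n^{-1/20}$. In each coordinate, choose a maximal set of cut points that, together with $0$ and $1$, are at mutual distances at least $\eta$. From now on $\mathcal T$ refers to this table. It has $m\le d/\eta$ thresholds in total.

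Call a table interval $(t,t']$ *long* if $t'-t>\sqrt\eta$, and *short* otherwise. For a long interval, maximality implies that $G_j$ is constant on $[t+\eta,t'-\eta]$. Call $[t+2\eta,t'-2\eta]$ its *core*.

Let $\mathcal F$ be generated by $X$ and the vector obtained from $U$ by collapsing each core to its midpoint. Then
$$\mathcal T\subset\mathcal Y\subset\mathcal F .$$

**Lemma 3.** There are $h^\circ\in\mathbb H^k$ and a $\mathcal T$-measurable function $f$ with values in $\mathbb R^k$ such that
$$|f|\le C/\eta,\qquad\|f-\tilde\ell\|_{L^2(P)}\lesssim n^{-\epsilon},\qquad|Pf|\le C/n,\qquad|P[fAh]|\le C\|h\|_2/n\tag{8}$$
for all $h\in\mathbb H$. Moreover, for every local $\theta$,
$$\dot\ell_\theta-A_\theta h^\circ=f+e_\theta+\rho_\theta,\tag{9}$$
where
$$E_\theta[e_\theta\mid\mathcal F]=0,\qquad|e_\theta|\le C/\eta,\qquad|\rho_\theta|\le CM/\eta,\qquad\|\rho_\theta\|_{L^2(P_\theta)}\lesssim n^{-\epsilon}.$$

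*Proof.* We treat one component of $\dot\ell$ at a time.

**Step 1: a least favorable direction with a uniform $L^q$ bound.** Let $J$ be the orthogonal projection of $L^2(0,1)^d$ onto those $h\in\mathbb H$ that are constant on the table intervals. It has norm at most 2 on every $L^q$.

Put $\Lambda=\Pi_{\mathcal T}AJ$. Both $\Lambda$ and its adjoint $\Lambda^*$ are bounded between the $L^q$ spaces for $4/3\le q\le4$, uniformly in the table. If $h=Jh$, Lemma 2(i) gives
$$\|h\|_2^2=P\Big[\Lambda h\sum_jh_j(U_j)\Big]\le\sqrt d\,\|h\|_2\|\Lambda h\|_2 .$$
Thus $N=\Lambda^*\Lambda+1-J$ satisfies $d^{-1}\le N\le C_1$ on $L^2$.

We now use the interpolation argument of Meyers [11]. The operator $1-N/C_1$ has norm at most $1-1/(dC_1)$ on $L^2$, and bounded norm on $L^4$. By the Riesz–Thorin theorem, there is a fixed $q\in(2,4)$ for which its $L^q$ norm is at most a fixed number below 1. The Neumann series then bounds $N^{-1}$ on $L^q$.

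Set $h^\circ=N^{-1}\Lambda^*\dot\ell$. Since $N$ commutes with $J$, we have $Jh^\circ=h^\circ$ and $\Lambda^*\Lambda h^\circ=\Lambda^*\dot\ell$. Since the table intervals have length at least $\eta$,
$$\|h^\circ\|_q\le C,\qquad\|h^\circ\|_\infty\le C\eta^{-1/2}.$$

**Step 2: the function $f$.** Let $f^\circ=\Pi_{\mathcal T}(\dot\ell-Ah^\circ)$. It has mean zero. For $h\in\mathbb H$, it is orthogonal to $AJh$ by Step 1, and to $A(h-Jh)$ by Lemma 2(ii). Hence $f^\circ$ is orthogonal to $A\mathbb H$ and to $\mathcal N$.

For every fixed $r$, $\|f^\circ\|_r\le C_r\eta^{-1/2}$. Put $f=f^\circ1\{|f^\circ|\le1/\eta\}$. Then $\|f-f^\circ\|_2^2\le C_r\eta^{r/2-2}$. Taking $r$ large gives $\|f-f^\circ\|_2\le C/n$. This proves (8), except for the bound on $f-\tilde\ell$.

**Step 3: $\mathcal F$ carries little more information than $\mathcal T$.** Write
$$\dot\ell-Ah^\circ=g-\sum_jh_j^\circ(u_j),\qquad g=\dot\ell-\sum_j\frac{H^\circ_j(u_j)}{\omega(u_j)}D_j\ell .$$
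The sum $\sum_jh_j^\circ(u_j)$ is $\mathcal T$-measurable. Hardy's inequality and (A2) give $\|g\|_q\le C$.

Let $\tau=\eta^{1/32}$. Choose a cutoff $0\le\chi\le1$ with Lipschitz constant $C/\tau$, equal to 1 on $[2\tau,1-2\tau]^d$ and to 0 outside $[\tau,1-\tau]^d$. Put $\bar g=g\,\chi(u)1\{w(x)\le\log n\}$. Hölder's inequality gives
$$\|g-\bar g\|_2\le C\tau^{1/2-1/q}.\tag{10}$$
Also $|H_j^\circ(s)-H^\circ_j(t)|\le C|s-t|^{1/2}$. By (A1), the supremum of $|\bar g|$ and the $\frac12$-Hölder constant of $\bar g$ in $u$ are therefore $\lesssim\tau^{-2}$.

Call $u$ *good* if each coordinate either lies in a core, or lies in both a short interval and $[\eta^{1/4},1-\eta^{1/4}]$. There are at most $\eta^{-1/2}$ long intervals per coordinate. So the probability that $U$ is not good is at most $C\eta^{1/4}$.

Fix $x$ with $w(x)\le\log n$; for other $x$, $\bar g$ vanishes. At a good point, $\Pi_{\mathcal F}\bar g$ is the average of $\bar g$ over the core coordinates, with weights proportional to $e^{\ell}$ and with the short coordinates held fixed.

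Between two good points of one cell, each short coordinate changes by at most $\sqrt\eta$, and its logit changes by at most $C\eta^{1/4}$. Thus the logarithms of the weights change by $\lesssim\eta^{1/4}$, and $\bar g$ changes by $\lesssim\tau^{-2}\eta^{1/4}$. So $\Pi_{\mathcal F}\bar g$ oscillates by $\lesssim\tau^{-2}\eta^{1/4}$ on the good part of each cell.

Approximate $\Pi_{\mathcal F}\bar g$ on each cell by its value at one fixed good $u$, or by zero if the cell has none. This approximation is $\mathcal T$-measurable. The best such approximation in $L^2$ is $\Pi_{\mathcal T}\bar g$, so
$$\|\Pi_{\mathcal F}\bar g-\Pi_{\mathcal T}\bar g\|_2\lesssim\tau^{-2}(\eta^{1/4}+\eta^{1/8})\lesssim\eta^{1/16}.\tag{11}$$

**Step 4: the decomposition.** Put $e=\bar g-\Pi_{\mathcal F}\bar g$ and $\rho=\dot\ell-Ah^\circ-f-e$. Then $|e|\le1/\eta$ and $|\rho|\le CM/\eta$. Also
$$\rho=(1-\Pi_{\mathcal T})(g-\bar g)+(\Pi_{\mathcal F}\bar g-\Pi_{\mathcal T}\bar g)+(f^\circ-f).$$
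By (10) and (11), $\|\rho\|_2\lesssim n^{-\epsilon}$.

Since $\Pi_{\mathcal Y}e=0$, we have $\Pi_{\mathcal Y}(\dot\ell-Ah^\circ)=f+\Pi_{\mathcal Y}\rho$. Projecting onto $\mathcal N^\perp$ gives
$$\|\tilde\ell-f^\circ\|_2\le\|f-f^\circ\|_2+\|\rho\|_2,$$
which completes (8).

For local $\theta$, put $\bar e=E_\theta[e\mid\mathcal F]$ and $e_\theta=e-\bar e$. Then (9) holds with
$$\rho_\theta=\rho+\bar e+(\dot\ell_\theta-\dot\ell)-(A_\theta-A)h^\circ .$$
The last two terms are bounded by $C\eta^{-1/2}|\theta-\theta_0|M$. By (2),
$$P_\theta\rho^2\le P\rho^2+C\eta^{-2}|\theta-\theta_0|,\qquad P_\theta\bar e^2=(P_\theta-P)[e\bar e]\le C\eta^{-2}|\theta-\theta_0|.$$
Since $\eta^{-2}|\theta-\theta_0|\lesssim n^{-2/5}$, the lemma follows. ∎

## 5. The score in the ghost experiment

Call an event *negligible* if its $\mathbb P_\theta$-probability is at most $Cn^{-2p}$. If $|\xi|\le Cn/\eta$, the part of $\xi$ on a negligible event has $L^p$ norm $o(1)$.

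Let $\delta=p/\sqrt n$, so that $\delta=o(\eta)$. By the Dvoretzky–Kiefer–Wolfowitz inequality, the following holds outside a negligible event:
$$\text{every column of $U$ and $V$ has empirical distribution function within $\delta/3$ of the identity.}\tag{12}$$
In that case $|U_{ij}-U_{ij}^*|\le\delta$ for all $i,j$.

The next lemma is our version of the principle in [14]. The random distortion carrying $U$ to $U^*$ is used only through a bound on its size.

**Lemma 4.** Uniformly in local $\theta$,
$$\Big\|\sum_if(U_i^*,X_i)-\sum_if(U_i,X_i)\Big\|_{p,\theta}\lesssim n^{7/20}.$$

*Proof.* Let $t\in\mathbb R^m$ list the thresholds. For $|s-t|_\infty\le\delta$, let $f_s$ have the same cell values as $f$, but thresholds $s$.

For a threshold $t_l$ in column $j$, put $r=\#\{i:V_{ij}\le t_l\}$. Then $U^*_{ij}\le t_l$ if and only if $U_{ij}\le U_{(r),j}$. Under (12) there is therefore a random $s$, with $|s-t|_\infty\le\delta$, such that $f(U_i^*,X_i)=f_s(U_i,X_i)$ for all $i$. We bound $\sum_i(f_s-f)(U_i,X_i)$ uniformly over this box.

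*The mean.* Let $H_j$ be the piecewise linear function that vanishes at $0$ and $1$ and equals $s_l-t_l$ at each threshold $t_l$ of column $j$. Its derivative satisfies $\|h\|_\infty\le2\delta/\eta=o(1)$. For $0\le r\le1$, put
$$\psi_r(u)=(u_j+rH_j(u_j))_j,\qquad q_r(u,x)=c_\theta(\psi_r(u)|x)\prod_j(1+rh_j(u_j)).$$
With integrals taken over $u$ and the law of $X$, a change of variables gives
$$P_\theta(f_s-f)=\int f\,(q_1-q_0).$$

We have $\partial_rq_r|_{r=0}=c_\theta A_\theta h$. Since $|H_j(u_j)|\le C\|h\|_\infty\,\omega(u_j+rH_j(u_j))$, condition (A1) gives
$$|\partial_r^2q_r|\le C\|h\|_\infty^2M(\psi_r(u),x)^2q_r .$$
The right side integrates to at most $C\|h\|_\infty^2$. Hence
$$|P_\theta(f_s-f)|\le|P_\theta[fA_\theta h]|+C\eta^{-1}\|h\|_\infty^2 .$$
The first-order term nearly vanishes. By (8), (2) and (A1),
$$|P_\theta[fA_\theta h]|\le C\|h\|_\infty\big(n^{-1}+\eta^{-1}|\theta-\theta_0|\big).$$
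Thus $n|P_\theta(f_s-f)|\lesssim\eta^{-3}=n^{3/20}$.

*The fluctuation.* The function $f_s-f$ is bounded by $C/\eta$ and is nonzero with probability at most $2m\delta$. The box contains at most $n^m$ points of the grid $t+n^{-1}\mathbb Z^m$.

Put $z=(m+2p)\log n\lesssim1/\eta$. By Bernstein's inequality and a union bound, outside a negligible event the centered sums at all grid points are at most
$$C\eta^{-1}\big(\sqrt{nm\delta z}+z\big)\lesssim\eta^{-2}n^{1/4}=n^{7/20}.$$

Outside another negligible event, no interval of length $1/n$ contains more than $p^2$ entries of any column of $U$. Rounding $s$ to the grid then changes the uncentered sum by at most $Cmp^2/\eta\lesssim n^{1/10}$. ∎

**Lemma 5.** Uniformly in local $\theta$,
$$\Big\|S(\theta)-\sum_if(U_i^*,X_i)+nI(\theta-\theta_0)\Big\|_{p,\theta}\lesssim n^{1/2-\epsilon}.$$

*Proof.* As in [2, 8], we subtract a nuisance score before conditioning. By Lemmas 1(i) and 2(iii), $S(\theta)$ is the conditional expectation of $\sum_i(\dot\ell_\theta-A_\theta h^\circ)(U_i,X_i)$ given $\mathcal O$.

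Taking means in (9) gives $P_\theta\rho_\theta=-P_\theta f$. Also, $f(U_i^*,X_i)$ is $\mathcal O$-measurable. Therefore
$$S(\theta)-\sum_if(U_i^*,X_i)+nP_\theta f=\mathbb E_\theta[T_1+T_2+T_3\mid\mathcal O],$$
where
$$T_1=\sum_i\big(f(U_i,X_i)-f(U_i^*,X_i)\big),\quad T_2=\sum_i\big(\rho_\theta(U_i,X_i)-P_\theta\rho_\theta\big),\quad T_3=\sum_ie_\theta(U_i,X_i).$$

Conditional expectation contracts $L^p$. Lemma 4 bounds $T_1$. By (3) and Lemma 3, $\|T_2\|_{p,\theta}\lesssim n^{1/2-\epsilon}+1/\eta$.

For $T_3$, let $\mathcal F_n$ be generated by $V$ and the $\mathcal F$-information of all $n$ observations. Then $\mathbb E_\theta[T_3\mid\mathcal F_n]=0$. Let $B$ be the event that $U^*_{ij}\in[t+\eta,t'-\eta]$ whenever $U_{ij}$ lies in the core of $(t,t']$. By (12), $B^c$ is negligible.

The field $\mathcal F_n$ determines the rank of every entry outside the cores. It also determines the set of ranks occupied by each core. Hence $B\in\mathcal F_n$. On $B$, the field $\mathcal F_n$ determines $Y^*$, because $G_j$ is constant on each of the intervals $[t+\eta,t'-\eta]$.

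So $\xi1_B$ is $\mathcal F_n$-measurable for every $\mathcal O$-measurable $\xi$. It follows that $\mathbb E_\theta[T_31_B\mid\mathcal O]=0$. The remaining term $T_31_{B^c}$ has $L^p$ norm $o(1)$.

Finally, (2), (8) and the identity $P[\tilde\ell\dot\ell^\top]=I$ give $n|P_\theta f-I(\theta-\theta_0)|\lesssim n^{1/2-\epsilon}$. ∎

## 6. Proof of Theorem 1

### Part (a)

Write $\theta_a=\theta_0+a/\sqrt n$ and
$$\mathcal E(a)=\log\frac{L_n^*(\theta_a)}{L^*_n(\theta_0)}-\frac{a^\top}{\sqrt n}\sum_if(U_i^*,X_i)+\tfrac12a^\top Ia .$$
Then $\mathcal E(0)=0$. By Lemma 5, $\|\nabla\mathcal E(a)\|_{p,\theta_a}\lesssim n^{-\epsilon}$ for $|a|\le\lambda$.

Taylor's formula gives
$$\sup_{|a|\le\lambda}\Big|\sum_i(\ell_{\theta_a}-\ell)(U_i,X_i)\Big|\le\frac\lambda{\sqrt n}\Big|\sum_i\dot\ell(U_i,X_i)\Big|+\frac{C\lambda^2}n\sum_iM(U_i,X_i).$$
By (3), the right side has $L^\lambda(\mathbb P_{\theta_0})$ norm at most $(\log n)^{C_2}$, where $C_2$ does not depend on $K'$. Fix $K'>\max(K,C_2)$.

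Let $\Omega$ be the event that the left side is at most $p$. Markov's inequality gives $\mathbb P_{\theta_0}(\Omega^c)\le e^{-\lambda}$. On $\Omega$, the density of $\mathbb P_{\theta_0}$ with respect to $\mathbb P_{\theta_a}$ is at most $e^p$. Hence, by (4),
$$\mathbb E_{\theta_0}\Big[1_\Omega\sup_{|a|\le\lambda}|\mathcal E(a)|^p\Big]\le(C\lambda)^pe^p\operatorname{avg}_{|a|\le\lambda}\mathbb E_{\theta_a}|\nabla\mathcal E(a)|^p\le\big((\log n)^Cn^{-\epsilon}\big)^p .$$
Therefore $\mathbb P_{\theta_0}(\sup|\mathcal E|>n^{-\epsilon/2})\le2e^{-\lambda}$.

This event depends only on $(U^*,X)$. By (7), the same expansion holds for the real data with probability tending to one. By (8) and Chebyshev's inequality, we may then replace $n^{-1/2}\sum_if(U_i,X_i)$ by $\Delta_n$, after decreasing $\epsilon$. This proves (a).

### Nonlocal parameters

We use Le Cam's testing argument in the ghost experiment. Let $\Theta_n=\{\theta\in\Theta:|\theta-\theta_0|>\lambda/\sqrt n\}$, and define the $\mathcal O$-measurable event
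$$\mathcal A=\Big\{\Big|\frac1n\sum_i\varphi(U_i^*,X_i)-P\varphi\Big|\le\frac{\epsilon_0\lambda}{4\sqrt n}\Big\}.$$
Because $U$ and $U^*$ have the same ranks,
$$\sum_i\big|1\{U^*_{ij}\le t\}-1\{U_{ij}\le t\}\big|=\Big|\sum_i1\{V_{ij}\le t\}-\sum_i1\{U_{ij}\le t\}\Big|.$$

Suppose $|\theta-\theta_0|\ge\lambda/(2\sqrt n)$. By (A3) and this identity, $\mathcal A$ forces one of finitely many sample averages to deviate from its $\mathbb P_\theta$-mean by at least $\epsilon\lambda/\sqrt n$. These are the averages of $\varphi(U_i,X_i)$, $1\{U_{ij}\le t\}$ and $1\{V_{ij}\le t\}$, where $t$ runs over the thresholds of $\varphi$. Hoeffding's inequality gives
$$\mathbb P_\theta(\mathcal A)\le Ce^{-\epsilon\lambda^2}.\tag{13}$$

Put $l(\theta)=L_n^*(\theta)/L_n^*(\theta_0)$. By Lemma 1(i), for any finite measure $\pi'$,
$$\mathbb E_{\theta_0}\Big[1_{\mathcal A}\int_{\Theta_n}l\,d\pi'\Big]\le Ce^{-\epsilon\lambda^2}.\tag{14}$$

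For the supremum we follow Ibragimov and Has'minskii [9] and work with a root of the likelihood ratio. Cover $\Theta_0\cap\Theta_n$ by at most $Cn^{k/2}$ balls of radius $n^{-1/2}$, centered in that set. On each ball $B$, inequality (4) applied to $l^{1/(k+1)}$ gives
$$\sup_Bl\le C\operatorname{avg}_B\big[l\,(1+|S/\sqrt n|^{k+1})\big].$$
Lemma 1(i) and (3) bound $\|S(\theta)/\sqrt n\|_{2k+2,\theta}$ uniformly on compact sets. Changing measure and using the Cauchy–Schwarz inequality and (13), we obtain
$$\mathbb E_{\theta_0}\Big[1_{\mathcal A}\sup_{\Theta_0\cap\Theta_n}l\Big]\le n^Ce^{-\epsilon\lambda^2}.\tag{15}$$

The bounds in (14) and (15) are eventually below $e^{-2\lambda}$. Apply Markov's inequality and then (7). The analogue of $\mathcal A$ for the real data has probability tending to one, by Chebyshev's inequality. Thus, with probability tending to one,
$$\int_{\Theta_n}\frac{L_n(\theta)}{L_n(\theta_0)}\,d\pi'(\theta)\le e^{-\lambda},\qquad\sup_{\Theta_0\cap\Theta_n}\frac{L_n(\theta)}{L_n(\theta_0)}\le e^{-\lambda}.\tag{16}$$

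### Part (b)

By (16), every maximizer equals $\theta_{\hat a}$ for some $|\hat a|\le\lambda$, with probability tending to one. Compare its likelihood with that at $a=I^{-1}\Delta_n=O_P(1)$. Part (a) gives
$$\tfrac12(\hat a-I^{-1}\Delta_n)^\top I(\hat a-I^{-1}\Delta_n)\le2n^{-\epsilon},$$
which proves (1).

### Part (c)

The unnormalized posterior density of $a$ is $\pi(\theta_a)L_n(\theta_a)/L_n(\theta_0)$. By (a), uniformly on $|a|\le\lambda$, it equals
$$(1+o_P(1))\,\pi(\theta_0)\exp\big(a^\top\Delta_n-\tfrac12a^\top Ia\big).$$
By (16) with $\pi'=\pi$, its mass outside this ball is at most $n^{k/2}e^{-\lambda}\to0$. Since $\Delta_n=O_P(1)$, convergence in total variation follows.

If $\pi$ has a finite mean, take $d\pi'=|\theta-\theta_0|\,d\pi$. The first absolute moment outside the ball is then at most $n^{(k+1)/2}e^{-\lambda}\to0$. So the posterior mean of $a$ is $I^{-1}\Delta_n+o_P(1)$. ∎

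## 7. Proof of Theorem 2

### (i) Non-Gaussian copulas

Put $s_j=-\log u_j$. Both $s_j$ and $\log s_j$ have bounded first and second derivatives in $v_j$.

*Clayton.* Up to a smooth function of $\theta$,
$$\ell_\theta=(1+\theta)\sum_js_j-(d+1/\theta)\log\Big(\sum_je^{\theta s_j}-d+1\Big).$$
Each $e^{\theta s_j}$ is at most the argument of the logarithm. Differentiation gives (A1) and shows that $D_j\ell$ is bounded.

*Gumbel.* With $\sigma=(s_1^\theta+s_2^\theta)^{1/\theta}\le s_1+s_2$,
$$\ell_\theta=s_1+s_2-\sigma+(\theta-1)\log(s_1s_2)+(1-2\theta)\log\sigma+\log(\sigma+\theta-1).$$
The derivatives of $\log\sigma=\theta^{-1}\log\sum_je^{\theta\log s_j}$ grow at most polynomially in $|v|$. Both $D_j\sigma$ and $D_j\log\sigma$ are bounded. So (A1) holds and $D_j\ell$ is bounded.

*Student.* Let $z_j$ be the $t_\nu$ quantile of $u_j$. Its first two $v_j$-derivatives are $O(1+|z_j|)$. Up to a smooth function of $\Sigma$,
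$$\ell=-\frac{\nu+d}2\log(1+z^\top\Sigma^{-1}z/\nu)+\frac{\nu+1}2\sum_j\log(1+z_j^2/\nu).$$
Its first and second derivatives in $(\Sigma,v)$ are bounded, locally uniformly in $\Sigma$.

Thus (A1) and (A2) hold in all three cases. For (A3), choose $y_j$ with $t_j=P(Y_j\le y_j)\in(0,1)$, and use the functions $1\{Y_j\le y_j,Y_l\le y_l\}$. It suffices that each bivariate copula has a strictly positive derivative in its parameter at $(t_j,t_l)$.

- For Gumbel, this holds because $\partial_\theta\sigma<0$.
- For Student, write the law as a Gaussian scale mixture. By Plackett's identity, the derivative of the bivariate normal distribution function in the correlation is its density.
- For Clayton, put $a=t_j^{-\theta}$ and $b=t_l^{-\theta}$. The derivative has the sign of $(a+b-1)\log(a+b-1)-a\log a-b\log b$. This is positive by strict convexity of $x\log x$.

### (ii) Gaussian models

Let $F=F_j$ be the distribution function of $Z_j=\beta_j^\top X+\zeta_j$. Primes on $F$ denote derivatives in $z$, and $\Phi$ is the standard normal distribution function. We have $U_j=F_j(Z_j)$. Take $w(x)=\epsilon|x|$, which is allowed because log-concave vectors have an exponential moment.

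**Condition (A1).** We first show that, locally uniformly in $\beta$,
$$F'\ge\epsilon F(1-F).\tag{17}$$
If $X'=0$, then $Z_j$ is log-concave, so $F'\circ F^{-1}$ is concave. This gives $F'\ge2F'(F^{-1}(\frac12))\min(F,1-F)$. Averaging over a bounded shift preserves the bound $F'\ge\epsilon F$ in the left tail and $F'\ge\epsilon(1-F)$ in the right tail. Continuity and positivity handle the remaining compact interval.

Every derivative of $F$ in $(z,\beta_j)$ of order one to three has the form
$$E\big[\mathrm{poly}(X,z-\beta_j^\top X)\,\Phi'(z-\beta_j^\top X)\big].$$
Split the expectation according to whether $|X|+|z-\beta_j^\top X|\le T$. This bounds it by $CT^CF'+Ce^{-\epsilon T}$. Take $T=C(1+\log(1/F'))$ and use (17). The derivative is then at most $CF'\,(1+|v_j|)^C$.

Regard $z_j=F_j^{-1}(u_j)$ as a function of $(v_j,\beta_j)$. Then
$$\partial_{v_j}z_j=\omega(u_j)/F'\le C,\qquad\partial_{\beta_j}z_j=-\partial_{\beta_j}F/F'.$$
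Thus $z_j$ and its first two derivatives grow at most polynomially in $|v_j|$. The function $\ell_\theta$ is the $N_d((\beta_j^\top x)_j,\Sigma)$ log density at $z$, minus $\sum_j\log F_j'(z_j)$. So (A1) follows.

**Condition (A2).** We have
$$D_j\ell=(\partial_{v_j}z_j)\big(E[\zeta_j\mid Z_j]-(\Sigma^{-1}\zeta)_j\big).$$
The Gaussian variable $(\Sigma^{-1}\zeta)_j-\zeta_j$ is independent of $(\zeta_j,X)$. It therefore suffices to bound the fourth central moment of $\zeta_j$ given $Z_j$.

Given $(Z_j,X')$, the law of $\zeta_j$ is either a point mass or has density proportional to $\Phi'$ times a log-concave function. By the Brascamp–Lieb inequality, its variance is at most 1 and its fourth central moment is bounded.

Its mean is a function of $Z_j-\beta_j^\top X'$ whose derivative is one minus that variance. This function is therefore 1-Lipschitz. Since $X'$ is bounded, (A2) follows.

**Condition (A3).** Choose $y_j$ and $t_j$ as in (i), and put $q_j=F_j^{-1}(t_j)$. Choose $b$ so large that $X$ restricted to $\{|X|\le b\}$ is not supported on an affine hyperplane.

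The mean of the bounded vector $(1,-X)1\{|X|\le b\}1\{Y_j\le y_j\}$ is
$$E\big[(1,-X)1\{|X|\le b\}\,\Phi(q_j-\beta_j^\top X)\big].$$
As a function of the free variables $(q_j,\beta_j)$, this is the gradient of a convex function with positive definite Hessian. Hence these means differ from their true values by at least $\epsilon\min(1,|\beta-\beta_0|)$.

At $\beta=\beta_0$, the mean of $1\{Y_j\le y_j,Y_l\le y_l\}$ has a positive derivative in $\Sigma_{jl}$, by Plackett's identity. Changing $\beta$ moves this mean by at most $C\min(1,|\beta-\beta_0|)$, uniformly in $\Sigma$. The two families of functions together give (A3). All three conditions pass to the stated submodels.

**The global maximum.** It suffices to prove (15) with the supremum over all of $\Theta_n$. By continuity we may use a countable dense subset $\Theta'\subset\Theta_n$.

Realize all parameters on one probability space by writing $Z_{ij}(\theta)=\gamma_j(\theta)^\top\xi_i$. Here $\xi_i$ consists of $X_i$ and an independent standard normal vector. Let $Y^*(\theta)$ be the resulting ghost data.

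The ordering of column $j$ is determined by the position of $\gamma_j(\theta)$ relative to $\binom n2$ hyperplanes in a space of fixed dimension. So, for given $(\xi,V)$, the array $Y^*(\theta)$ almost surely takes at most $n^C$ values as $\theta$ ranges over $\Theta'$.

Regard $\mathcal A$ as a set of pairs $(y,X)$. The proof of Lemma 1(i) gives
$$\begin{aligned}\mathbb E_{\theta_0}\Big[1_{\mathcal A}\sup_{\Theta'}l\Big]&=\mathbb E\sum_{y:\,(y,X)\in\mathcal A}\ \sup_{\theta\in\Theta'}\mathbb P(Y^*(\theta)=y\mid X,V)\\&\le\mathbb E\,\#\{Y^*(\theta):\theta\in\Theta',\ (Y^*(\theta),X)\in\mathcal A\}\\&\le n^C\,\mathbb P\big(\exists\,\theta\in\Theta':(Y^*(\theta),X)\in\mathcal A\big).\end{aligned}$$

As in the proof of (13), the last event forces a sample average to deviate from its mean by $\epsilon\lambda/\sqrt n$. The averages involving $V$ do not depend on $\theta$. Each of the others is an average of a fixed bounded function times the indicator that $\xi_i$ lies in an intersection of at most $d$ half-spaces.

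These functions form a bounded Vapnik–Chervonenkis class. The Vapnik–Chervonenkis inequality bounds the last probability by $n^Ce^{-\epsilon\lambda^2}$. So (15) and (16) hold over all of $\Theta_n$.

With probability tending to one, the continuous function $L_n$ therefore attains its global maximum, and does so only in the local ball. The proof of Theorem 1(b) then gives (1). ∎
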